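\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introThm}{Theorem}
\newtheorem*{introCor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathrm{FF}}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bP}{\mathbf P}
\newcommand{\bW}{\mathbb W}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
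\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Maps from the Fargues--Fontaine curve to proper schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a L\"uroth theorem for the Fargues--Fontaine curve of a $p$-adic field $F$. Every subfield of its function field of finite transcendence degree over $F$ is the function field of a rationally connected variety, and every smooth projective rationally connected variety with an $F$-point occurs. Thus a proper $F$-scheme receives a non-constant map from the curve, after a finite extension of $F$, exactly when it contains a rational curve over $\bar F$. The underlying result is that Zariski dense maps from the curve are very free, also in the logarithmic sense. We deduce the $abc$ theorem and the Mordell conjecture for the curve, and a uniform bound on the degree of algebraic relations in $(B_{\rm cris}^+)^{\varphi=p^d}$.
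\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a finite extension of $\bQ_p$ with uniformizer $\varpi$ and residue field $k=\mathbb F_q$. We fix a complete algebraically closed non-Archimedean field $C$ containing $k$, with valuation ring $V$ and pseudo-uniformizer $t$. We write $\FF$ for the Fargues--Fontaine curve of $F$ and $C$, regarded as an $F$-scheme, and $K$ for its function field. For $F=\bQ_p$ and $C=\mathbb C_p^\flat$, the field $K$ is the fraction field of Fontaine's ring $B_{\rm cris}^{\varphi=1}$.

Let $X$ be a proper $F$-scheme. Ivanov found that rational curves govern the perfect loop space $LX$, whose $V$-points are the maps $\Spec\bW(V)[\varpi^{-1}]\to X$. A rational curve on $X$ prevents $LX$ from being ind-representable \cite[Corollary 4.4]{Iva26}, while $LX$ is a scheme if $X$ has a proper model with no rational curve in its geometric special fibre \cite[Theorem 5.1]{Iva26}. These hypotheses are not complementary. The special fibre enters because the proof is local on $\cY=\Spa\bW(V)\smallsetminus\{[t]=0\}$: it rests on the rationality of the reductions of points of $\cY$.

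This raises the question whether there is a global form of rationality, which constrains the generic fibre directly. We show that there is one for the quotient of $\cY\smallsetminus\{\varpi=0\}$ by Frobenius, that is, for the Fargues--Fontaine curve. A map $\FF\to X$ can be thought of as a Frobenius-invariant loop which may have an essential singularity at $\varpi=0$. For such maps we obtain a complete dichotomy, with no reference to a model. We do not decide for which $X$ the functor $LX$ itself is ind-representable.

\subsection*{A L\"uroth theorem}
We call a smooth projective $F$-variety \emph{rationally connected} if it is so over $\bar F$. A map $\FF\to X$ to a variety is \emph{dense} if its image is Zariski dense. For proper $X$, dense maps are the same as $F$-embeddings $F(X)\hookrightarrow K$. They exist in all dimensions, because $K$ has infinite transcendence degree over $F$.

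\begin{introThm}[see Theorem \ref{thm:luroth}]
Every subextension of $K/F$ of finite transcendence degree is the function field of a smooth projective rationally connected $F$-variety. Conversely, every such variety with an $F$-point receives a dense map from $\FF$.
\end{introThm}

\begin{introCor}[see Corollary \ref{cor:dichotomy}]
For a proper $F$-scheme $X$, one has $X(\FF\times_FF')=X(F')$ for all finite extensions $F'/F$ if and only if every map $\bP^1_{\bar F}\to X_{\bar F}$ is constant.
\end{introCor}

For example, take the Fermat surface of degree $p+1\geq4$. Its reduction modulo $p$ is unirational \cite{Shi74}, so it is covered by rational curves. Nevertheless, every non-constant map from $\FF$ to the surface factors through a curve of genus zero in characteristic $0$.

\subsection*{Positivity and its Diophantine consequences}
The theorem above follows from a more precise one.

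\begin{introThm}[see Theorem \ref{thm:main}]
Let $X$ be a smooth projective $F$-variety of positive dimension and let $f\colon\FF\to X$ be dense. Then all slopes of $f^*T_X$ are positive. Moreover, for every strict normal crossings divisor $D\subseteq X$,
\[
\deg f^*\omega_X(D)<\#f^{-1}(D).
\]
\end{introThm}

This is Vojta's inequality with truncated counting function and no error term. For $X=\bP^1$ it is an $abc$ theorem for $\FF$ (Corollary \ref{cor:abc}). We also show that $n+1$ algebraically dependent elements of $(B^+_{\rm cris})^{\varphi=p^d}$ satisfy a relation of degree at most $(nd)^{n-1}$ (Corollary \ref{cor:relations}), and that a non-isotrivial curve of genus at least two over $K$ has finitely many $K$-points (Corollary \ref{cor:mordell}).

\subsection*{Earlier work}
The curve $\FF$ is known to resemble $\bP^1$ in its Picard group and vector bundles \cite{FF18}, and in being geometrically simply connected \cite{FF18,Ked18}. These facts alone do not exclude dense maps to simply connected varieties, such as K3 surfaces or surfaces of large degree in $\bP^3$. Fargues conjectured that $K$ is a $(C_1)$-field \cite{Far20}. That is a statement on the existence of points, whereas our main results go in the opposite direction. The Jacobian criterion of Fargues--Scholze \cite[Theorem IV.4.2]{FS} describes the moduli of maps $f$ for which $f^*T_X$ has positive slopes. By our theorem, every map to a proper scheme satisfies this hypothesis once the target is replaced by a resolution of the closure of the image. Tangent spaces to such moduli spaces are studied by Howe \cite{How25}, and Howe--Li \cite{HL26} apply Banach-analytic methods to Banach--Colmez spaces.

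\medskip
\noindent\textbf{Outline of proof of Theorem \ref{thm:main}.}
The curve $\FF$ is not of finite type over a field, so the usual tools (its tangent bundle, Hom-schemes, generic smoothness) are unavailable. We work instead with a vector bundle $\cT$ on $\FF$, whose sections are the first-order deformations of $f$ preserving the orders of contact with $D$.

We first show that $\cT$ has at least one positive slope (\S\ref{sec:move}). As $X$ is defined over $F$, we can move $f$ by moving the field $C$ inside a larger field. The space of such motions is connected, so the distance by which $f$ moves takes all small real values. This is impossible if $H^0(\cT)$ is finite-dimensional over $F$.

We then study the part $\cF\subseteq\cT$ of positive slopes (\S\ref{sec:free}). It need not come from a distribution on $X$, so we repeatedly enlarge $F(X)$ inside $K$ by the field of definition of $\cF$. The degree of $\cF$ cannot increase in this process, and $\cF$ stabilizes. At that point we can use ideas from the theory of positive foliations: $\cF$ is integrable by the slope argument of Miyaoka \cite{Miy87}, and algebraic by that of Bost \cite{Bos01} and Bogomolov--McQuillan \cite{BM16} (see also \cite{KST07}). So $\cF$ is the relative tangent bundle of a fibration. Applying the first step to the base of this fibration shows that the base is a point.

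\subsection*{Statement of AI use}
This article, including its proofs, was produced by an AI model.

\section{Notation and preliminaries}

\subsection{The curve}
Let $\bW(V)$ be the ring of ramified Witt vectors. For $0<\rho<1$ the Gauss norm $|\sum[x_i]\varpi^i|_\rho=\sup|x_i|\rho^i$ on $\bW(V)[\varpi^{-1},[t]^{-1}]$ is multiplicative. Let $B$ be the completion for all these norms, and $B_I$ the completion for those with $\rho$ in a compact interval $I$. Put $P_d=B^{\varphi=\varpi^d}$, so that $\FF=\Proj\bigoplus_{d\geq0}P_d$. We use the following facts from \cite[Chapters 2, 6 and 8]{FF18} and \cite[Chapter II]{FS}.

\begin{itemize}
\item[(A)] $\FF$ is an integral regular Noetherian scheme of dimension one, with $H^0(\cO(d))=P_d$ and $P_0=F$. In particular $F$ is algebraically closed in $K$. Each closed point $y$ has degree one and is the divisor of some $\ell_y\in P_1$. Its residue field $k(y)$ is complete and algebraically closed.

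\item[(B)] Every vector bundle is a direct sum of stable bundles $\cO(\lambda)$, $\lambda\in\bQ$. The rank $h$ of $\cO(\lambda)$ is the denominator of its slope $\lambda$, and $\End\cO(\lambda)$ is a central division algebra of dimension $h^2$ over $F$. Slopes add under tensor products, and $\cO(\lambda)$ is compatible with extension of $C$. The space $H^0(\cO(\lambda))$ is zero for $\lambda<0$ and infinite-dimensional for $\lambda>0$. For $\lambda\geq0$ one has $H^1(\cO(\lambda))=0$.

\item[(C)] The map $\mathrm{Log}(s)=\sum_{n\in\bZ}[s^{q^{-n}}]\varpi^n$ is a group isomorphism from the maximal ideal of $V$, with a Lubin--Tate group law, onto $P_1$.

\item[(D)] For $I=[\rho^q,\rho]$ the Banach algebra $B_I$ is a principal ideal domain, and $\Spec B_I\to\FF$ is faithfully flat.
\end{itemize}

We call a vector bundle \emph{positive} if all its slopes are $>0$. We write $\cE^{>0}$ for the largest positive subbundle of $\cE$, and $\cE_K$ for the generic fibre. There are no non-zero maps from a positive bundle to a bundle with slopes $\leq0$. Hence $\cE^{>0}$ is functorial, and the target of a generically surjective map from a positive bundle is positive. A non-zero coherent quotient of a positive bundle has positive degree.

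For a closed point $y$ we denote by $\cO_y$, $\fm_y$ and $\ord_y$ its local ring, maximal ideal and valuation, and by $\hO_y\subseteq\widehat K_y$ the completions.

\subsection{Spaces of sections}
Fix $\rho$ and write $|\cdot|=|\cdot|_\rho$. This induces an absolute value on $K$. For a vector bundle $\cE$, a basis of $\cE_K$ gives a maximum norm on $H^0(\cE)\subseteq\cE_K$, which up to equivalence is independent of the basis. Maps of bundles induce bounded maps on $H^0$, and injective maps induce topological embeddings. The next lemma is standard in the theory of Banach--Colmez spaces.

\begin{lm}\label{lm:closed}
For every vector bundle $\cE$, the space $H^0(\cE)$ is an $F$-Banach space. For every map $\cE\to\cE'$, the image of $H^0(\cE)\to H^0(\cE')$ is closed.
\end{lm}
\begin{proof}
The subspace $P_m\subseteq B$ is closed. On it we have $\rho^{qm}|x|_{\rho^q}=|x|_\rho^q$, so by log-convexity of the Gauss norms its topology is defined by $|\cdot|$. Embed $\cE$ into some $\cO(m)^r$. By (D), $H^0(\cE)$ is the intersection of $P_m^r$ with a $B_I$-submodule of $B_I^r$. Such a submodule is closed, as $B_I$ is Noetherian. This proves the first claim.

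Let $\cN$ be the kernel of $\cE\to\cE'$. By the first claim we may replace $\cE'$ by the image of $\cE$. As $H^1(\cN^{>0})=0$, we may also replace $\cE$ by $\cE/\cN^{>0}$, and so assume that $\cN$ has slopes $\leq0$. For $\lambda\geq0$ the global sections of $\cO(\lambda)$ span its generic fibre, since their span is non-zero and stable under $\End(\cO(\lambda))\otimes_FK=\End_K(\cO(\lambda)_K)$. Dualizing, we get an injection $\cN\to\cO^r$. Push out along it to obtain an extension
\[
0\to\cO^r\to\cE''\to\cE'\to0
\]
with $\cE\subseteq\cE''$. The map $H^0(\cE'')\to H^0(\cE')$ is surjective, hence open. The preimage of the subspace in question is $H^0(\cE)+F^r$, which is closed.
\end{proof}

\subsection{Models and derivations}
Let $L$ be a finitely generated subextension of $K/F$. From now on, a \emph{model} of $L$ is a pair $\bX=(X,D)$, where $X$ is a smooth projective $F$-variety with function field $L$, and $D$ is a possibly empty strict normal crossings divisor. The inclusion $L\subseteq K$ extends to a dense map $f\colon\FF\to X$.

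A model $\bX'$ of $L'\supseteq L$ \emph{dominates} $\bX$ if $X'\dashrightarrow X$ is a morphism and $D'$ contains the preimage of $D$. By resolution of singularities such models exist. One can moreover arrange that finitely many given elements of $L'^\times$ define morphisms $X'\to\bP^1$ and have divisors supported on $D'$.

For a closed point $y\in\FF$, let $U_y\subseteq L^\times$ be the group of functions whose divisor near $f(y)$ is supported on $D$. Let $\cT(\bX)$ be the subsheaf of the constant sheaf $\Der_F(L,K)$ defined by the following condition on $\partial$ at each $y$: there is some $c\in\fm_y^{-1}$ such that
\begin{equation}\label{eq:T}
\partial u/u\equiv c\cdot\ord_y(u)\mod\cO_y\qquad\text{for all }u\in U_y.
\end{equation}
Informally, $c$ is the velocity of the point $y$. A local ring is additively generated by its units, so \eqref{eq:T} implies $\partial(\cO_{X,f(y)})\subseteq\cO_y$.

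For any subfield $L\subseteq K$, let $L_y$ denote its algebraic closure in $\widehat K_y$. A derivation $L\to\widehat K_y$ extends uniquely to $L_y$, and we use the same letter for the extension.

\begin{lm}\label{lm:T}
Let $\bX$ be a model of $L$ and let $N=\dim X$.
\begin{itemize}
\item[(i)] $\cT(\bX)$ is a vector bundle. It contains $f^*T_X(-\log D)$, with quotient $\bigoplus_{y\in f^{-1}(D)}k(y)$. It suffices to check \eqref{eq:T} for elements $u_1,\dots,u_N\in U_y$ such that the $d\log u_i$ form a basis of $\Omega^1_X(\log D)$ at $f(y)$.
\item[(ii)] If $\bX'$ dominates $\bX$, restriction defines a generically surjective map $\cT(\bX')\to\cT(\bX)$. It is surjective if $(X',D')\to(X,D)$ is toroidal.
\item[(iii)] For each $y$ there are $z_1,\dots,z_N\in L_y\cap\hO_y$ such that $\partial\mapsto(\partial z_i)_i$ identifies $\cT(\bX)_y\otimes\hO_y$ with $\hO_y^N$. We call these \emph{coordinates at $y$}.
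\end{itemize}
\end{lm}
\begin{proof}
Let $D_j$ be the components of $D$ through $f(y)$, and let $e_j$ be the multiplicity of $f^*D_j$ at $y$. Then $v_y=\sum_je_j\mathrm{Res}_{D_j}$ is a vector in the fibre of $f^*T_X(-\log D)$ at $y$. It is non-zero exactly when $f(y)\in D$, and it satisfies $\langle v_y,d\log u\rangle=\ord_y(u)$ for $u\in U_y$. These forms $d\log u$ generate $\Omega_X^1(\log D)$ at $f(y)$. Hence, for any lift $\tilde v_y$ of $v_y$,
\[
\cT(\bX)_y=f^*T_X(-\log D)_y+\fm_y^{-1}\tilde v_y .
\]
This gives (i).

In (ii), the logarithmic differential of $X'\to X$ sends $v'_y$ to $v_y$, because $U_y\subseteq U'_y$. As the characteristic is zero, this differential is generically surjective, and it is surjective for a toroidal morphism.

For (iii), choose $u_i$ as in (i) and put $m_i=\ord_y(u_i)$. If all $m_i$ vanish, take $z_i=u_i$. Otherwise we may assume $m_1>0$. As $k(y)$ is algebraically closed of characteristic zero, there is a uniformizer $z_1$ of $\hO_y$ with $z_1^{m_1}=u_1$. For $i>1$ let $z_i$ be the unit $u_iz_1^{-m_i}$. Integrality of all $\partial z_i$ is then equivalent to \eqref{eq:T} for the $u_i$, where one can take $c=\partial z_1/z_1$.
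\end{proof}

\begin{lm}\label{lm:integral}
Let $y\in\FF$ be a closed point and $a\in L_y\cap\hO_y$. Every model of $L$ is dominated by a model $\bX$ of $L$ such that $\partial a\in\hO_y$ for all $\partial\in\cT(\bX)_y$. If $a\in L$, a single $\bX$ works for all $y$ with $a\in\cO_y$.
\end{lm}
\begin{proof}
If $a\in L$, choose $\bX$ so that $a$ defines a morphism to $\bP^1$. Then $a\in\cO_y$ implies $a\in\cO_{X,f(y)}$, and hence $\partial a\in\cO_y$.

In general, put $R=L\cap\cO_y$. If $R=L$, then $L_y\subseteq\hO_y$ and $da=\sum b_j\,dr_j$ with $b_j\in L_y$ and $r_j\in R$, so we are done by the first case.

Otherwise $R$ is a discrete valuation ring. Let $u$ be a uniformizer, put $e=\ord_y(u)$, and choose $\xi\in\hO_y$ with $\xi^e=u$. The discrete valuation rings $R[\xi]\subseteq L(\xi,a)\cap\hO_y$ have the same uniformizer $\xi$ and have residue characteristic zero. So this extension is unramified, and
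\[
da=b\,d\xi+\textstyle\sum_jb_j\,dr_j\qquad\text{with }b,b_j\in\hO_y,\ r_j\in R.
\]
Choose $\bX$ so that the $r_j$ define morphisms to $\bP^1$ and $u\in U_y$. For $\partial\in\cT(\bX)_y$, both $\partial r_j$ and $\partial\xi=\xi\,\partial u/(eu)$ then lie in $\hO_y$.
\end{proof}

By Lemma \ref{lm:T}(ii), the conclusion of Lemma \ref{lm:integral} persists for all models dominating $\bX$.

\section{Non-constant maps have many deformations}\label{sec:move}

We show here that $\cT(\bX)$ has a positive slope whenever $\dim X>0$. Let $C'$ be a complete algebraically closed extension of $C$. An isometric $k$-embedding $\iota\colon C\to C'$, not necessarily the inclusion, induces a homomorphism of $F$-algebras $B(C)\to B(C')$. It commutes with $\varphi$, and we denote it by $\iota$ as well.

\begin{lm}\label{lm:move}
Let $0\neq\ell\in P_1^n$. For every sufficiently small $\varepsilon>0$ there are $C'$ and $\iota$ as above with $|\iota(\ell)-\ell|=\varepsilon$.
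\end{lm}
\begin{proof}
Let $\bar k\subseteq C$ be the algebraic closure of $k$, which is trivially valued, and put $A=C\widehat\otimes_{\bar k}C$. The graded ring of $C\otimes_{\bar k}C$ for the tensor norm is $\operatorname{gr}C\otimes_{\bar k}\operatorname{gr}C$. This is a domain, as $\bar k$ is algebraically closed. So the norm of $A$ is multiplicative, and $A$ has no non-trivial idempotents. By Shilov's idempotent theorem \cite[Theorem 7.4.1]{Ber90}, the Berkovich spectrum $\mathcal M(A)$ is connected.

A point $x\in\mathcal M(A)$ gives two isometric embeddings of $C$ into a completed algebraic closure $C'$ of its residue field. Regard the first as the inclusion and call the second $\iota$. Write $\ell_i=\mathrm{Log}(s_i)$. Subtraction in a formal group is ordinary subtraction multiplied by a unit. So (C) gives
\[
|\iota(\ell)-\ell|=\psi\Bigl(\max_i|1\otimes s_i-s_i\otimes1|_x\Bigr),\qquad\text{where }\psi(r)=\max_{m\in\bZ}r^{q^{-m}}\rho^m .
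\]
The function $\psi$ is continuous on $[0,1)$ and vanishes only at $0$. Hence $|\iota(\ell)-\ell|$ is a continuous function of $x$. It vanishes at the point given by the multiplication $A\to C$. It is positive at the tensor norm, because some $s_i$ does not lie in $\bar k$. The lemma follows from the intermediate value theorem.
\end{proof}

\begin{lm}\label{lm:infinite}
Let $0\neq\ell\in P_1^n$, and let $G_1,\dots,G_m$ be homogeneous polynomials over $F$ vanishing at $\ell$. Then the $F$-vector space
\[
H=\Bigl\{\delta\in P_1^n\;:\;\sum_i\frac{\partial G_j}{\partial T_i}(\ell)\,\delta_i=0\text{ for all }j\Bigr\}
\]
is infinite-dimensional.
\end{lm}
\begin{proof}
Let $J\colon\cO(1)^n\to\bigoplus_j\cO(\deg G_j)$ be the Jacobian matrix at $\ell$, so that $H=H^0(\ker J)$. Suppose that $H$ is finite-dimensional. By (B), $\ker J$ then has slopes $\leq0$, and $H$ does not change when $C$ is enlarged.

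The norm takes only countably many values on $H$. Choose positive numbers $\varepsilon_\nu\to0$ which are not among these values. By Lemma \ref{lm:move} there are embeddings $\iota_\nu$ such that $\delta_\nu=\iota_\nu(\ell)-\ell$ has norm $\varepsilon_\nu$. After amalgamating their targets over $C$, we may assume that they all map to one field $C'$. We now work over $C'$.

As $G_j$ has coefficients in $F$, we have $G_j(\ell+\delta_\nu)=\iota_\nu(G_j(\ell))=0$. Therefore $|J\delta_\nu|=O(\varepsilon_\nu^2)$. By Lemma \ref{lm:closed} and the open mapping theorem, there are $h_\nu\in H$ with $|\delta_\nu-h_\nu|=O(\varepsilon_\nu^2)$. For large $\nu$ the ultrametric inequality gives $|h_\nu|=\varepsilon_\nu$, contrary to the choice of $\varepsilon_\nu$.
\end{proof}

\begin{prop}\label{prop:oneslope}
If $\bX$ is a model of a field $L\neq F$, then $\cT(\bX)^{>0}\neq0$.
\end{prop}
\begin{proof}
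As $X$ is quasi-compact, there is a finite set $\Sigma\subseteq L^\times$ which generates $L$ over $F$ and which, for every $y$, contains elements $u_1,\dots,u_N$ as in Lemma \ref{lm:T}(i). Let $S\subseteq\FF$ be the set of zeros and poles of the elements of $\Sigma$. It is finite and non-empty. By (A), each $u\in\Sigma$ is an $F^\times$-multiple of $\prod_{y\in S}\ell_y^{\ord_y(u)}$.

Apply Lemma \ref{lm:infinite} to $\ell=(\ell_y)_{y\in S}$ and to generators of its homogeneous ideal of relations over $F$. Each $\delta\in H$ defines a derivation $\ell_y\mapsto\delta_y$ from $F[\ell_y:y\in S]$ to $\bigoplus_dP_d$. Extend it to the fraction field and restrict it to $L$. We obtain $\partial_\delta\in\Der_F(L,K)$ with
\[
\partial_\delta u/u=\sum_{y\in S}\ord_y(u)\,\delta_y/\ell_y\qquad(u\in\Sigma).
\]
Thus \eqref{eq:T} holds everywhere, with $c=\delta_y/\ell_y$ for $y\in S$ and $c=0$ otherwise. So $\partial_\delta\in H^0(\cT(\bX))$.

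If $\partial_\delta=0$, the formula shows that no $\delta_y/\ell_y$ has a pole, so $\delta_y\in F\ell_y$ for all $y$. Hence $\delta\mapsto\partial_\delta$ has finite-dimensional kernel, and $H^0(\cT(\bX))$ is infinite-dimensional. We conclude by (B).
\end{proof}

\section{Dense maps are very free}\label{sec:free}

\begin{thm}\label{thm:main}
For every model $\bX=(X,D)$ the bundle $\cT(\bX)$ is positive. In particular $f^*T_X$ is positive, and if $\dim X>0$ then $\deg f^*\omega_X(D)<\#f^{-1}(D)$.
\end{thm}

The second sentence follows from the first by Lemma \ref{lm:T}(i). We need two more lemmas for the proof.

Put $\cF(\bX)=\cT(\bX)^{>0}$. We say that a model $\bX'$ dominating $\bX$ is \emph{rigid over $\bX$} if $H^0(\cT(\bX'))\to H^0(\cT(\bX))$ is injective. This relation is transitive. It is automatic when $\bX'$ and $\bX$ are models of the same field.

\begin{lm}\label{lm:degree}
If $\bX'$ is rigid over $\bX$, then either $\cF(\bX')\to\cF(\bX)$ is an isomorphism or $\deg\cF(\bX')<\deg\cF(\bX)$.
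\end{lm}
\begin{proof}
The kernel has no global sections, so it has negative degree unless it is zero. The cokernel is a quotient of a positive bundle, so it has positive degree unless it is zero.
\end{proof}

Let $\bX$ be a model of $L$, and let $r$ be the rank of $\cF=\cF(\bX)$. Choose $w_1,\dots,w_r\in L$ and a basis $\partial_1,\dots,\partial_r$ of $\cF_K$ such that $\partial_iw_j=\delta_{ij}$. Define
\[
L'=L(\partial_ix\;:\;x\in L,\ 1\leq i\leq r)\subseteq K .
\]
This field is finitely generated.

Let $z_1,\dots,z_N$ be coordinates at a closed point $y$. As $\cF$ is a subbundle, we can number them so that $\cF_y\otimes\hO_y$ has a basis $\nabla_1,\dots,\nabla_r$ with $\nabla_iz_j=\delta_{ij}$ for $j\leq r$. We have $\partial_i=\sum_{j\leq r}(\partial_iz_j)\nabla_j$ and $\partial_iz_j\in L'_y$. Inverting this matrix gives
\begin{equation}\label{eq:frame}
\nabla_i\in L'_y\partial_1+\dots+L'_y\partial_r .
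\end{equation}

\begin{lm}\label{lm:rigid}
The field $L'$ has a model which is rigid over $\bX$.
\end{lm}
\begin{proof}
Extend the $w_i$ to a transcendence basis $w_1,\dots,w_N$ of $L$. For all but finitely many $y$ we can take $z_j=w_j$ and $\nabla_i=\partial_i$. At each of the remaining points fix some choice of $z_j$ and $\nabla_i$. In all cases $\nabla_iz_j\in L'_y\cap\hO_y$. By Lemma \ref{lm:integral} there is therefore a model $\bX'$ of $L'$ dominating $\bX$ such that
\begin{equation}\label{eq:second}
\partial(\nabla_iz_j)\in\hO_y\qquad\text{for all }y,\,i,\,j\text{ and all }\partial\in\cT(\bX')_y .
\end{equation}

Let $\partial\in H^0(\cT(\bX'))$ vanish on $L$. Then $\partial$ is $L$-linear, so each $\partial\circ\partial_i\colon L\to K$ is a derivation. Define a $K$-linear map
\[
\theta\colon\cF_K\to\cT(\bX)_K/\cF_K,\qquad\partial_i\mapsto\partial\circ\partial_i .
\]
By \eqref{eq:frame} and the Leibniz rule, its extension to $\widehat K_y$ sends $\nabla_i$ to the class of $\partial\circ\nabla_i$. By \eqref{eq:second} and Lemma \ref{lm:T}(iii), this derivation lies in $\cT(\bX)_y\otimes\hO_y$. So $\theta$ is regular at every $y$, and defines a map of bundles $\cF\to\cT(\bX)/\cF$.

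The source is positive and the target has slopes $\leq0$, so $\theta=0$. Thus $\partial\circ\partial_i$ lies in $\cF_K$. It kills $w_1,\dots,w_r$, so it is zero. This means that $\partial$ vanishes on $L'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\dim X>0$. By Lemma \ref{lm:T}(ii) it suffices to find a model dominating $\bX$ for which the theorem holds.

\smallskip
\emph{Step 1: stabilization.} Among the models rigid over $\bX$, choose one for which $\deg\cF$ is minimal. Call it $\bX_0$, with field $L_0$. Put $\cF=\cF(\bX_0)$ and let $r$ be its rank, so that $r\geq1$ by Proposition \ref{prop:oneslope}. By Lemma \ref{lm:degree},
\begin{equation}\label{eq:stable}
\cF(\bX')\stackrel{\sim}{\longrightarrow}\cF\qquad\text{for every model $\bX'$ rigid over $\bX_0$.}
\end{equation}
Choose $w_i\in L_0$ and $\partial_i\in\cF_K$ as above. Applying Lemma \ref{lm:rigid} repeatedly, we obtain models $\bX_n$ of fields $L_n$, with $L_{n+1}=L_n'$ and with $\bX_{n+1}$ rigid over $\bX_n$. By \eqref{eq:stable} the same $w_i$ can be used at every stage, and the resulting derivations $\partial_i\colon L_n\to L_{n+1}$ are compatible. They define derivations $\partial_1,\dots,\partial_r$ of $\Lambda=\bigcup_nL_n$. By construction, $\Lambda$ is its own smallest subfield which contains $L_0$ and is stable under the $\partial_i$.

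For each closed point $y$, choose $\nabla_1,\dots,\nabla_r$ as in \eqref{eq:frame} for the model $\bX_0$, and put $R_y=\Lambda_y\cap\hO_y$. The $\nabla_i$ are derivations of $\Lambda_y$. We claim that
\begin{equation}\label{eq:preserve}
\nabla_i(R_y)\subseteq R_y .
\end{equation}
Indeed, any $a\in R_y$ is algebraic over some $L_n$. By Lemma \ref{lm:integral} there is a model $\bX'$ of $L_n$ dominating $\bX_n$ such that $\cT(\bX')_y$ sends $a$ into $\hO_y$. This model is rigid over $\bX_0$, so $\cF_y\subseteq\cT(\bX')_y$ by \eqref{eq:stable}. The claim follows.

\smallskip
\emph{Step 2: the $\partial_i$ commute.} Fix $n$ and consider the $K$-linear map
\[
\textstyle\bigwedge^2\cF_K\to\cT(\bX_n)_K/\cF_K,\qquad\partial_i\wedge\partial_j\mapsto[\partial_i,\partial_j]|_{L_n}.
\]
By the Leibniz rule, its extension to $\widehat K_y$ sends $\nabla_i\wedge\nabla_j$ to the class of $[\nabla_i,\nabla_j]$. This derivation preserves $R_y$ by \eqref{eq:preserve}, so it lies in $\cT(\bX_n)_y\otimes\hO_y$ by Lemma \ref{lm:T}(iii). We thus have a map of bundles $\bigwedge^2\cF\to\cT(\bX_n)/\cF(\bX_n)$, which vanishes for slope reasons. So $[\partial_i,\partial_j]|_{L_n}$ lies in $\cF_K$. It kills $w_1,\dots,w_r$, and hence is zero.

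\smallskip
\emph{Step 3: there are enough constants.} Let $M\subseteq\Lambda$ be the common kernel of the $\partial_i$. We show that $\Lambda$ has transcendence degree $r$ over $M$.

Let $\Delta$ be an effective divisor on $\FF$ of degree $d>0$. Let $x_1,\dots,x_h\in\Lambda$ be linearly independent over $M$, with poles bounded by $\Delta$. Let $\cW^i\subseteq\cO^h$ be the subbundle with generic fibre
\[
\Bigl\{c\in K^h\;:\;\textstyle\sum_jc_j\,\partial^\alpha x_j=0\text{ for all multi-indices $\alpha$ with }|\alpha|<i\Bigr\}.
\]
We have $\cW^i=0$ for large $i$, by the usual Wronskian argument. Namely, if the equations for all $\alpha$ had a non-zero solution in $K^h$, they would have one in $\Lambda^h$. Take such a solution $c$ of minimal support, with one entry equal to $1$. Each $\partial_l c$ is a solution with smaller support, hence is zero. So $c\in M^h$, a contradiction.

The expressions $\sum_jc_j\partial^\alpha x_j$ with $|\alpha|=i$ define an injection of $(\cW^i/\cW^{i+1})_K$ into $(\Sym^i\cF_K)^\vee$. We claim that it extends to a map of bundles
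\begin{equation}\label{eq:graded}
\cW^i/\cW^{i+1}\hookrightarrow(\Sym^i\cF)^\vee(\Delta).
\end{equation}
Let $c\in\cW^i_y$. Let $\Theta$ be a differential operator of order $\leq i$ in the $\partial_l$, with coefficients in $\Lambda_y$. Then $\sum_jc_j\Theta x_j$ depends only on the symbol of $\Theta$ in degree $i$. Let $s$ be one of the $x_j$ with minimal order at $y$, so that $x_j/s\in R_y$ for all $j$. For $|\alpha|=i$, the operator $\Theta=s\,\nabla_1^{\alpha_1}\cdots\nabla_r^{\alpha_r}\,s^{-1}$ has symbol $\nabla^\alpha$. By \eqref{eq:preserve} we have $\sum_jc_j\Theta x_j\in s\hO_y$. The $\nabla^\alpha$ form a basis of $\Sym^i\cF_y\otimes\hO_y$, and $s$ is a section of $\cO(\Delta)$. This proves the claim.

The slopes of $\cF$ are positive with denominator at most $r$, so they are at least $1/r$. The target of \eqref{eq:graded} therefore has slopes $\leq d-i/r$. Let $h_i$ be the rank of $\cW^i/\cW^{i+1}$. As $\cO^h$ has degree zero, we get
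\begin{equation}\label{eq:slope}
\sum_iih_i\leq rdh,\qquad h_i\leq\binom{i+r-1}{r-1}.
\end{equation}
The indices $i\leq2rd$ thus account for at least half of $h=\sum h_i$, and so $h\leq2\binom{2rd+r}{r}$.

Now take any $r+1$ elements of $\Lambda$. There are $\binom{m+r+1}{r+1}$ monomials of degree $\leq m$ in them, and their poles are bounded by a divisor of degree $O(m)$. By the bound just obtained, at most $O(m^r)$ of these monomials are linearly independent over $M$. So the $r+1$ elements are algebraically dependent over $M$. On the other hand, $w_1,\dots,w_r$ are algebraically independent over $M$, since $\partial_iw_j=\delta_{ij}$.

\smallskip
\emph{Step 4: the field of constants is $F$.} By Step 3 there is a finitely generated subextension $M_0$ of $M/F$ such that $L_0M_0$ is algebraic over $M_0(w_1,\dots,w_r)$. The latter field is stable under the $\partial_i$, hence so is $L_0M_0$. Therefore $\Lambda=L_0M_0$ is finitely generated. It follows that $\Lambda=L_n$ for some $n$, that $M$ is finitely generated, and that $\cF_K=\Der_M(\Lambda,K)$.

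Suppose $M\neq F$. We use weak toroidalization \cite[Theorem 1.1]{ADK13}. It states that, in characteristic zero, projective birational modifications of source and target turn a dominant morphism of varieties into a toroidal morphism of smooth varieties with strict normal crossings boundaries. The boundary of the source can be required to contain the preimage of a given proper closed subset. So there are a model $\bX'$ of $\Lambda$ dominating $\bX_n$ and a model $\bY$ of $M$, with a toroidal morphism $\bX'\to\bY$.

By Lemma \ref{lm:T}(ii), the map $\cT(\bX')\to\cT(\bY)$ is surjective. Its kernel is the subbundle with generic fibre $\Der_M(\Lambda,K)=\cF_K$. By \eqref{eq:stable} this kernel is $\cT(\bX')^{>0}$. Hence $\cT(\bY)$ has slopes $\leq0$, which contradicts Proposition \ref{prop:oneslope}. So $M=F$, and $\cT(\bX_n)=\cF$ is positive.
\end{proof}

\section{Subfields of $K$ are rationally connected}

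We first turn positivity into a bound on degrees.

\begin{prop}\label{prop:volume}
Let $X$ be a smooth projective $F$-variety of dimension $N\geq1$, let $f\colon\FF\to X$ be dense, and let $\cL$ be a nef and big line bundle on $X$. Then
\[
(\cL^N)\leq\bigl((N+1)\deg f^*\cL\bigr)^N .
\]
\end{prop}
\begin{proof}
Put $d=\deg f^*\cL$ and $v=(\cL^N)$. Then $h=\dim H^0(X,\cL^m)$ is asymptotic to $vm^N/N!$. Filter the trivial bundle $H^0(X,\cL^m)\otimes\cO_{\FF}$ by the order of vanishing along the graph of $f$. The $i$-th graded piece, of rank $h_i$ say, embeds into $\Sym^i(f^*\Omega^1_X)\otimes f^*\cL^m$.

By Theorem \ref{thm:main} the slopes of $f^*T_X$ are at least $1/N$. As in \eqref{eq:slope}, this gives $\sum ih_i\leq Nmdh$. On the other hand, $\sum_{i<s}h_i\leq\binom{s+N-1}{N}$, so
\[
\sum_iih_i\;\geq\;\sum_{s\geq1}\max\Bigl\{0,\,h-\binom{s+N-1}{N}\Bigr\}\;=\;(1+o(1))\,\frac{N}{N+1}\,v^{1/N}mh .
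\]
Letting $m\to\infty$ gives $v^{1/N}\leq(N+1)d$.
\end{proof}

\begin{thm}\label{thm:luroth}\leavevmode
\begin{itemize}
\item[(i)] Every subextension $L$ of $K/F$ of finite transcendence degree is finitely generated, and every smooth projective $F$-variety with function field $L$ is rationally connected.
\item[(ii)] If $X$ is a smooth projective rationally connected $F$-variety with $X(F)\neq\varnothing$, then there is a dense map $\FF\to X$.
\end{itemize}
\end{thm}
\begin{proof}
(i) We may assume $L\neq F$. A transcendence basis of $L$ defines a dense map $\FF\to\bP^N$. Let $d$ be the degree of the pullback of $\cO(1)$. Apply Proposition \ref{prop:volume} to the pullback of $\cO(1)$ to a model of a finite extension of $F(\bP^N)$ inside $K$. It shows that every such extension has degree at most $((N+1)d)^N$. So $L$ is finitely generated.

Let $X$ be a smooth projective variety with function field $L$. The function field of the maximal rationally connected quotient of $X_{\bar F}$ is a Galois-stable subfield of $L\otimes_F\bar F$, so it descends to a subfield of $L$. Let $Y$ be a smooth projective variety with this function field, and let $g\colon\FF\to Y$ be the corresponding dense map.

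Suppose $\dim Y>0$. The base of the maximal rationally connected fibration is not uniruled \cite{GHS03}, and hence $\omega_Y$ is pseudo-effective \cite{BDPP13}. So for an ample line bundle $\cL$ and every $m\geq1$, some positive power of $\omega_Y^m\otimes\cL$ has a non-zero section over $F$. As $g$ is dense, this section has non-zero pullback. Thus $m\deg g^*\omega_Y+\deg g^*\cL\geq0$ for all $m$, and $\deg g^*\omega_Y\geq0$. This contradicts Theorem \ref{thm:main}. Hence $Y$ is a point.

\smallskip
(ii) Let $N=\dim X$. By \cite[Theorem 1.4]{Kol99} there is an $F$-morphism $\bP^1\to X$ along which $T_X$ is ample. Composing it with a non-constant map $\FF\to\bP^1$, we obtain $f\colon\FF\to X$ such that $f^*T_X$ has slopes $\geq1$. We deform $f$ to a dense map by Newton's method.

Embed $X$ into $\bP^n$. Let $G$ be a column of forms generating its ideal, and let $S$ be a matrix of forms whose rows generate the relations between them, so that $SG=0$. The map $f$ is given by some $x^0\in P_d^{n+1}$ without common zero. Let $J$ be the Jacobian matrix of $G$ at $x^0$. As $X$ is smooth, we obtain an exact sequence of bundles
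\[
\cO(d)^{n+1}\stackrel{J}{\longrightarrow}\cE_1\xrightarrow{\,S(x^0)\,}\cE_2 ,
\]
in which $\ker J$ is an extension of $f^*T_X$ by $\cO$. So $H^1(\ker J)=0$, and the sequence remains exact on global sections.

Fix a closed point $y$ and an evaluation map $B\to k(y)$. Number the coordinates so that $x^0_0(y)\neq0$ and so that $x_1/x_0,\dots,x_N/x_0$ are \'etale coordinates on $X$ at $f(y)$. Let $a^0\in k(y)^N$ be their values at $y$. For $a\in k(y)^N$ and $x\in P_d^{n+1}$ put
\[
\Phi_a(x)=\bigl(G(x),\ (x_i(y)-a_ix_0(y))_{1\leq i\leq N}\bigr)\in H^0(\cE_1)\times k(y)^N .
\]
Let $\Psi$ be the differential of $\Phi_{a^0}$ at $x^0$. Since $H^1(\cO)=H^1(f^*T_X(-y))=0$, the space $H^0(\ker J)$ surjects onto the fibre of $f^*T_X$ at $y$. Hence $\Psi$ has image $H^0(\ker S(x^0))\times k(y)^N$.

Suppose that $|x-x^0|\leq\varepsilon$ and $|a-a^0|\leq\varepsilon$. In what follows, the implied constants do not depend on $x$, $a$ or the small number $\varepsilon$. We have
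\[
|S(x^0)G(x)|=|(S(x^0)-S(x))G(x)|=O(\varepsilon|\Phi_a(x)|).
\]
By Lemma \ref{lm:closed} and the open mapping theorem, applied first to $S(x^0)$ and then to $\Psi$, there is some $\delta\in P_d^{n+1}$ with
\[
|\delta|=O(|\Phi_a(x)|)\qquad\text{and}\qquad|\Phi_a(x)+\Psi\delta|=O(\varepsilon|\Phi_a(x)|).
\]
If $|\delta|\leq\varepsilon$, then $|\Phi_a(x+\delta)|=O(\varepsilon|\Phi_a(x)|)$.

Fix a sufficiently small $\varepsilon$. For all $a$ close enough to $a^0$, the iteration $x\mapsto x+\delta$ starting at $x^0$ then converges to some $x$ with $\Phi_a(x)=0$ and $x_0(y)\neq0$. The field $k(y)$ contains $\mathbb C_p$, so it has infinite transcendence degree over $F$. We may therefore take the $a_i$ algebraically independent over $F$. Then $x$ defines a $K$-point of $X$ at which $x_1/x_0,\dots,x_N/x_0$ are algebraically independent, and this point extends to a dense map.
\end{proof}

\begin{cor}\label{cor:dichotomy}
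For a proper $F$-scheme $X$ the following are equivalent:
\begin{itemize}
\item[(i)] every $\bar F$-morphism $\bP^1_{\bar F}\to X_{\bar F}$ is constant;
\item[(ii)] $X(F')\to X(\FF\times_FF')$ is bijective for every finite extension $F'/F$.
\end{itemize}
\end{cor}
\begin{proof}
The scheme $\FF\times_FF'$ is the Fargues--Fontaine curve of $F'$. Assume (i); we may take $F'=F$. By Theorem \ref{thm:luroth}, the closure of the image of a map $\FF\to X$ has a rationally connected resolution. By (i) this closure is a point, and by (A) its residue field is $F$. Conversely, a non-constant map from $\bP^1$ is defined over some $F'$, and we may compose it with a non-constant map $\FF\times_FF'\to\bP^1_{F'}$.
\end{proof}

\subsection{Diophantine consequences}

\begin{cor}[$abc$]\label{cor:abc}
Let $d\geq1$, and let $a,b,c\in P_d$ have no common zero on $\FF$ and satisfy $a+b=c$. Then $abc$ has at least $d+1$ distinct zeros on $\FF$.
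\end{cor}
\begin{proof}
The map $(a:c)\colon\FF\to\bP^1$ has degree $d$, so it is dense. Apply Theorem \ref{thm:main} with $D=\{0,1,\infty\}$.
\end{proof}

\begin{cor}\label{cor:relations}
Let $n,d\geq1$. If $x_0,\dots,x_n\in P_d$ are algebraically dependent over $F$, then they satisfy a non-trivial homogeneous relation over $F$ of degree at most $(nd)^{n-1}$.
\end{cor}
\begin{proof}
We may assume that the $x_i$ are not all zero. Eigenspaces of $\varphi$ for distinct eigenvalues are linearly independent, so the ideal of relations is homogeneous. It defines a subvariety $Z\subseteq\bP^n$ of dimension $N\leq n-1$. There is a dense map $\FF\to Z$ along which $\cO(1)$ has degree at most $d$.

If $N=0$, then $Z$ is an $F$-point. Otherwise Proposition \ref{prop:volume}, applied to a resolution of $Z$, gives $\deg Z\leq((N+1)d)^N\leq(nd)^{n-1}$. A general linear projection shows that $Z$ lies on a hypersurface of degree at most $\deg Z$.
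\end{proof}

\begin{cor}[Mordell]\label{cor:mordell}
Let $Z$ be a smooth projective geometrically connected curve of genus at least two over $K$. If $Z_{\bar K}$ is not defined over $\bar F$, then $Z(K)$ is finite.
\end{cor}
\begin{proof}
Descend $Z$ to a curve $Z_0$ over a finitely generated subextension $M$ of $K/F$. Let $L\subseteq K$ be generated over $M$ by the residue fields of all points of $Z(K)$.

Suppose that $L$ has infinite transcendence degree. Then for every $n$ there are $n$ points of $Z(K)$ which together map to the generic point of $Z_0^n$. So $M(Z_0^n)$ embeds into $K$, and by Theorem \ref{thm:luroth} it is the function field of a rationally connected $F$-variety. However, by \cite[Theorem 1.3]{CHM97}, a sufficiently high fibre power of a family of curves of genus at least two admits a dominant rational map to a positive-dimensional variety of general type. This is a contradiction.

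So $L$ has finite transcendence degree, and by Theorem \ref{thm:luroth} it is finitely generated. Then $Z(K)=Z_0(L)$ is finite, by the Mordell conjecture for function fields of characteristic zero \cite{Gra65}, applied to $L\otimes_F\bar F$.
\end{proof}

\begin{rem}
The bounds in Proposition \ref{prop:volume} and Corollary \ref{cor:abc} are attained. By (B), the projective bundle of lines in $\cO(\frac1{N+1})$ is $X\times_F\FF$ for a Severi--Brauer variety $X$ of dimension $N$. A non-zero section of $\cO(\frac1{N+1})$ spans a trivial subbundle. It defines a map $f\colon\FF\to X$ with $f^*T_X\cong\cO(\frac1N)$. This bundle has no non-zero positive subsheaf of smaller rank, so $f$ is dense, by Theorem \ref{thm:main} applied to a resolution of the closure of its image. For $\cL=\omega_X^{-1}$ we get $\deg f^*\cL=1$ and $(\cL^N)=(N+1)^N$.

For $N=1$ the variety $X$ is a conic, and $f$ is a solution of an equation $\alpha\ell_1^2+\beta\ell_2^2=\ell_3^2$ with $\ell_i\in P_1$. This is an $abc$ triple with $d=2$ and three zeros. On $\bP^1$, the Mason--Stothers theorem would require $d+2$ zeros.
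\end{rem}

\begin{rem}
Theorem \ref{thm:main} fails for $F=k(\!(\varpi)\!)$, since $p$-power Frobenius applied to a relation $a+b=c$ in $P_1$ violates Corollary \ref{cor:abc}. We do not know whether Corollary \ref{cor:dichotomy} holds in that case.
\end{rem}

\end{document}
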